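\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\qq}{\mathbf{q}}
\newcommand{\ii}{\boldsymbol{i}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\id}{\operatorname{id}}
\begin{document}
\title[Bi-Lipschitz classification of function-germs]{Bi-Lipschitz
classification of two variable complex analytic function-germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all complex analytic function-germs at $0\in\C^2$ under (right)
bi-Lipschitz equivalence. The complete invariant consists of finitely many
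terms of Puiseux series attached to the polar arcs, together with an element of
a finite abelian group which links the tangent lines to one another. We also
show that bi-Lipschitz equivalent germs are subanalytically bi-Lipschitz
equivalent. The rigidity theorem of C\^amara and Fernandes for quasihomogeneous
polynomials is a special case of the classification.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Two analytic function-germs $f,g\colon(\C^2,0)\to(\C,0)$ are (right)
\emph{bi-Lipschitz equivalent} if $f=g\circ\Phi$ for a germ of bi-Lipschitz
homeomorphism $\Phi$ of $(\C^2,0)$. This relation is coarser than analytic
equivalence: it does not see the cross-ratio in Whitney's family
\begin{equation}\label{eq:whitney}
xy(y-x)(y-tx),\qquad t\neq0,1
\end{equation}
(cf.\ \cite{K,FR}). It is finer than topological equivalence, for which a
complete discrete invariant is known \cite{P}. Indeed, Henry and Parusi\'nski
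\cite{HP1} found continuous bi-Lipschitz moduli, namely the leading coefficients
of $f$ along its polar arcs.

Further necessary conditions have been found since then. P\u{a}unescu and
Tib\u{a}r \cite{PT} proved that the gradient canyons of Koike, Kuo and
P\u{a}unescu \cite{KKP} are preserved, with their degrees and contacts. Nguyen
\cite{N} and Migus, P\u{a}unescu and Tib\u{a}r \cite{MPT1} obtained moduli of
higher order by comparing canyons on which $f$ has the same order, and the
multiplicities of the canyons were shown to be invariant in \cite{MPT2}. The
goal of a complete list of invariants is stated in \cite{MPT1}. For
non-homogeneous quasihomogeneous polynomials the classification is due to
C\^amara and Fernandes \cite{CF}: after results on families in \cite{FR2,CR},
they proved that two such polynomials are bi-Lipschitz equivalent only if they
are analytically equivalent.

In this paper we solve the classification problem for all germs, reduced or
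not. We outline the invariants here and define them in Section~\ref{sec:inv}.
Let $\ell_1,\dots,\ell_r$ be the lines of the tangent cone of $f$, with
multiplicities $k_1,\dots,k_r$. A \emph{framing} of $f$ is a choice of suitably
normalized linear coordinates for each line. The \emph{portrait} of $f$ at a
line records the canyons tangent to it, the leading terms of their differences,
and finitely many terms derived from the values of $f$ on them. The
\emph{phase} of the framing is an element of a finite abelian group that depends
only on $k_1,\dots,k_r$.

\begin{theorem}\label{thm:main}
Let $f,g\colon(\C^2,0)\to(\C,0)$ be non-zero analytic function-germs, each with
an arbitrary framing. The following statements are equivalent:
\begin{enumerate}
\item $f$ and $g$ are bi-Lipschitz equivalent.
\item $f=g\circ\Phi$ for a bi-Lipschitz homeomorphism germ $\Phi$ which is
subanalytic, and semialgebraic if $f$ and $g$ are polynomials.
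\item The frames of $g$ can be reordered and rescaled so that $f$ and $g$ have
the same multiplicities $(k_1,\dots,k_r)$, the same portrait at each line, and
the same phase.
\end{enumerate}
\end{theorem}

Condition (3) amounts to finitely many comparisons of coefficients
(Remark~\ref{rem:finite}). The phase cannot be left out. If
$\lambda^3=1\neq\lambda$, then the members $f_1$ and $f_\lambda$ of the family
\begin{equation}\label{eq:example}
f_\lambda=x^3y^3+x^5y^2+\lambda x^2y^5+x^{10}+y^{10}
\end{equation}
have the same portraits, but they are not bi-Lipschitz equivalent.

Theorem~\ref{thm:main} also allows us to compare bi-Lipschitz and analytic
equivalence beyond the quasihomogeneous case. Let $F$ be quasihomogeneous of
weighted degree $\nu$, with coprime weights $p<q$. It is \emph{non-homogeneous},
in the sense of \cite{CF}, if its height function $P(z)=F(1,z)$ has at least two
distinct roots. A germ $f$ has \emph{principal part} $F$ if all terms of $f-F$
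have weighted degree greater than $\nu$.

\begin{corollary}\label{cor:qh}
Let $f$ have a non-homogeneous principal part $F$, and suppose that
$\ord_0f=\ord_0F$. This equality is automatic if $F$ has an isolated
singularity.
\begin{enumerate}
\item[a)] Every germ bi-Lipschitz equivalent to $f$ has principal part $F$ in
suitable analytic coordinates.
\item[b)] Suppose that $F$ has an isolated singularity and that $P'$ has simple
roots. Then a germ $g$ is bi-Lipschitz equivalent to $f$ iff, in suitable
analytic coordinates, all terms of $g-f$ have weighted degree at least
$\nu+q-p$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:three}
Two germs of order at most $3$ are bi-Lipschitz equivalent iff they are
analytically equivalent.
\end{corollary}

The proof of Corollary~\ref{cor:qh}\,a) recovers the theorem of \cite{CF}
(Remark~\ref{rem:CF}). The exponent in b) is that of the determinacy theorem of
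Fernandes and Ruas \cite{FR}, so the new part of b) is the ``only if''. The
bound in Corollary~\ref{cor:three} is optimal by (\ref{eq:whitney}).

Our proof that (1) implies (3) builds on the ideas of
\cite{HP1,HP2,PT,N,MPT1} and on the blow-up argument of \cite{CF}, which we
apply at every scale between the tangent cone and the canyons. For the converse,
we interpolate between the canyons to get an approximate equivalence, and then
we correct it.

\section{Frames, portraits and phases}\label{sec:inv}

\noindent\textbf{Notation.} We write $A\lesssim B$ for $A=O(B)$, $A\approx B$
for $A\lesssim B\lesssim A$, and $A\sim B$ for $A=B(1+o(1))$. Puiseux series are
convergent, and they are evaluated after a choice of $\log x$. When $X\sim x$ we
always take $\log X=\log x+o(1)$. \emph{Conjugation} is the substitution
$\log x\mapsto\log x+2\pi\ii$. We set $|x|^\infty=0$. Objects attached to $g$
carry a tilde.

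\medskip
\noindent\textbf{Frames.} Let $f$ have order $m$ and initial form $H$. Let
$\ell$ be a line of $\{H=0\}$, of multiplicity $k$. A \emph{frame} at $\ell$ is a
basis $(e,n)$ of $\C^2$ with $e\in\ell$ and
\[
H(xe+yn)\equiv x^{m-k}y^k\pmod{y^{k+1}}.
\]
Frames clearly exist. To \emph{rescale} a frame is to replace it by $(ce,bn)$,
where $b,c\in\C^*$ and $c^{m-k}b^k=1$. A \emph{framing} of $f$, or of $H$, is an
ordering of the lines together with a frame at each of them.

\medskip
\noindent\textbf{Canyons.} We recall this notion from \cite{KKP,PT}, working in
the coordinates $(x,y)$ of a frame. The theorems of Weierstrass and Puiseux,
applied to $x^{1-m}f_y(x,xz)$, give
\begin{equation}\label{eq:fy}
f_y(x,y)=U(x,y/x)\,x^{m-k}\prod_{s=1}^{k-1}(y-\gamma_s(x)),
\end{equation}
where $U$ is analytic, $U(0,0)=k$ and $\ord\gamma_s>1$. The $\gamma_s$ are the
\emph{polar arcs} at $\ell$. Let $\gamma$ be one of them and let
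$h=\ord f(x,\gamma(x))$, so that $m<h\le\infty$. Define $d\in(1,\infty]$ by
\begin{equation}\label{eq:d}
m-k+\sum_s\min\{d,\ord(\gamma-\gamma_s)\}=h-1.
\end{equation}
The \emph{canyon} of $\gamma$ is the set of Puiseux series $\beta$ with
$\ord(\beta-\gamma)\ge d$, and $d$ is its \emph{degree}. Integrating
(\ref{eq:fy}), we get
\begin{equation}\label{eq:value}
f(x,y)=f(x,\gamma(x))+O(|x|^{h+d-1})\quad\text{when }y-\gamma(x)=O(|x|^d).
\end{equation}
Hence all polar arcs in a canyon have the same $h$ and the same $d$, and
distinct canyons are disjoint. We do not identify conjugate canyons.

We number the canyons and attach the following data to the $i$-th one, besides
$h_i$ and $d_i$:
\begin{itemize}
\item its \emph{multiplicity} $\mu_i$, the number of $s$ such that $\gamma_s$
lies in it;
\item its \emph{centre} $\alpha_i$, obtained from any of its members by deleting
the terms of exponent $\ge d_i$;
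\item its \emph{value} $v_i(x)=f(x,\alpha_i(x))$, which has order $h_i$.
\end{itemize}
For $i\ne j$ let $\delta_{ij}=\ord(\alpha_i-\alpha_j)$. Then
$1<\delta_{ij}<\min\{d_i,d_j\}$ and
\begin{equation}\label{eq:h}
\sum_i\mu_i=k-1,\qquad h_i-1=m-k+\mu_id_i+\sum_{j\ne i}\mu_j\delta_{ij}.
\end{equation}

\medskip
\noindent\textbf{Portrait.} The Puiseux series with leading term $x$ form a group
under composition. Those congruent to $x$ modulo $x^\delta$, that is, modulo
terms of exponent $\geq\delta$, form a normal subgroup. If $v_i\neq0$, write
$v_i=a_iu_i^{h_i}$ with $a_i\in\C^*$ and $u_i\sim x$. The \emph{portrait} of $f$
in the frame consists of the following data, up to renumbering the canyons:
\begin{enumerate}
\item[(P1)] the multiplicities $\mu_i$ and the leading terms of the $v_i$ (zero
if $v_i=0$);
\item[(P2)] the leading terms of the differences $\alpha_i-\alpha_j$;
\item[(P3)] the series $u_i\circ u_j^{-1}$ modulo $x^{\delta_{ij}}$, for $i\ne j$
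with $v_iv_j\neq0$.
\end{enumerate}
The leading terms in (P1) give the invariant of \cite{HP1}. When $h_i=h_j$, the
first non-trivial term in (P3) gives the second level invariant of
\cite{N,MPT1}.

Suppose that $f$ and $g$ share (P1) and (P2). For $v_i\ne0$, the series
$\varphi_i=\tilde u_i^{-1}\circ u_i$ is the unique solution of
\begin{equation}\label{eq:phi}
\tilde v_i\circ\varphi_i=v_i,\qquad\varphi_i\sim x.
\end{equation}
By normality of the subgroups above, $f$ and $g$ share (P3) iff
\begin{equation}\label{eq:lip}
\varphi_i-\varphi_j=O(\alpha_i-\alpha_j)
\end{equation}
whenever $v_iv_j\ne0$.

\begin{lemma}\label{lem:phi}
Suppose that $f$ and $g$ have the same $m$, $k$ and portrait in given frames.
Then $\tilde d_i=d_i$. Moreover, $\varphi_i$ can be defined for every $i$ so that
(\ref{eq:phi}) and (\ref{eq:lip}) hold for all indices and conjugation permutes
the triples $(\alpha_i,\tilde\alpha_i,\varphi_i)$.
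\end{lemma}

\begin{proof}
The degrees agree by (\ref{eq:h}). A permutation $\pi$ of the canyons that
preserves (P2) is trivial. Indeed, along a non-trivial cycle the differences
$\alpha_{\pi(i)}-\alpha_i$ would all have the same leading term, and their sum is
zero. So the bijection $\alpha_i\mapsto\tilde\alpha_i$ is the only one that
preserves (P2). Therefore it commutes with conjugation, and so does the solution
of (\ref{eq:phi}) for $v_i\neq0$.

If all the values vanish, put $\varphi_i=x$. Otherwise, for $v_i=0$, let
$\varphi_i$ be the mean of the $\varphi_j$ over those $j$ that maximize
$\delta_{ij}$ subject to $v_j\ne0$. This rule commutes with conjugation. To check
(\ref{eq:lip}), consider the indices $l$ with $v_l\ne0$ and
$\ord(\alpha_l-\alpha_i)\ge\delta_{ij}$. If there are none, then
$\varphi_i=\varphi_j$. If there are some, then $\varphi_i$ and $\varphi_j$ are
means of such $\varphi_l$, and these agree modulo $x^{\delta_{ij}}$.
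\end{proof}

We call $\ell$ \emph{rigid} if some $v_i$ is non-zero. The germ $f$ has $k$
Puiseux roots of order $>1$, counted with multiplicity. If $k'$ of them are
distinct, then exactly $k-k'$ polar arcs are roots of $f$. So a non-rigid line
has $k'=1$. Its portrait is empty if $k=1$, and otherwise it consists of one
canyon with value $0$. In particular, this portrait depends only on $k$.

\medskip
\noindent\textbf{Phase.} Let $(e_i,n_i)$, $1\le i\le r$, be a framing. Put
\[
L_j=\det(e_j,\cdot\,),\qquad \Delta_{ji}=L_j(e_i)\ \ (j\ne i),\qquad
\Delta_{ii}=L_i(n_i),
\]
and write $H=A\prod_jL_j^{k_j}$. The condition defining a frame at $\ell_i$ reads
$A\prod_j\Delta_{ji}^{k_j}=1$. Choose $\log A$ and logarithms $\omega_{ji}$ of the
$\Delta_{ji}$, subject to $\omega_{ij}=\omega_{ji}+\pi\ii$ for $i>j$. Then
\begin{equation}\label{eq:N}
N_i=\frac1{2\pi\ii}\Big(\log A+\sum_{j=1}^rk_j\omega_{ji}\Big)
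\end{equation}
is an integer. The \emph{phase} of the framing is the class of
$(N_1,\dots,N_r)$ in
\[
\Gamma=\Z^r\big/\big\langle\,\epsilon_1+\dots+\epsilon_r,\ \ k_i\epsilon_i,\ \
k_j\epsilon_i+k_i\epsilon_j\ (i\ne j)\,\big\rangle,
\]
where $(\epsilon_i)$ is the standard basis. The three kinds of relations are
exactly the effects of changing $\log A$, $\omega_{ii}$, and the pair
$(\omega_{ij},\omega_{ji})$. So the phase is well defined, and each of its
representatives comes from some choice of logarithms.

\begin{remark}\label{rem:finite}
Multiplying $n_i$ by $\exp(2\pi\ii/k_i)$ adds $\epsilon_i$ to the phase. At a
non-rigid line this does not affect the portrait, so the coordinate $N_i$ can be
adjusted at will. At a rigid line, a rescaling multiplies the leading coefficient
of a value of order $h$ by a determination of $c^h$. Hence only finitely many
rescalings produce a given portrait. To test condition (3) of
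Theorem~\ref{thm:main}, one thus tries finitely many orderings and rescalings,
and compares the phases modulo the $\epsilon_i$ of the non-rigid lines.
\end{remark}

\section{The gradient near a tangent line}

Fix a frame at a line $\ell$ with $k\ge2$. For a non-critical point $\pp=(x,y)$,
we write $\pp\to\ell$ if $(x,y/x)\to(0,0)$. Put
\[
\rho_j=|y-\alpha_j(x)|+|x|^{d_j},\qquad w=|x|^{m-k}\prod_j\rho_j^{\mu_j}.
\]
An index $i$ is \emph{closest} to $\pp$ if it minimizes $|y-\alpha_i(x)|$. In that
case, for small $x$ and $j\neq i$,
\begin{equation}\label{eq:closest}
\rho_j\approx|y-\alpha_j|\approx|y-\alpha_i|+|\alpha_i-\alpha_j|\gtrsim\rho_i.
\end{equation}
A sequence $\pp\to\ell$ is \emph{inner} if $y-\alpha_i=O(|x|^{d_i})$ for a fixed
$i$. It is \emph{outer} if $|x|^{d_j}=o(|y-\alpha_j|)$ for all $j$. Every sequence
$\pp\to\ell$ has an inner or an outer subsequence. By (\ref{eq:h}),
\begin{equation}\label{eq:vprime}
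|v_j'(x)|\approx w(x,\alpha_j(x))\quad\text{for all }j.
\end{equation}

\begin{lemma}\label{lem:grad}
Let $\pp\to\ell$, with closest index $i$.
\begin{enumerate}
\item[a)] $f_x=v_i'(x)+o(w)$ and $|\nabla f|\approx w$.
\item[b)] Along an inner sequence, $|f_x|\approx w$. Along an outer sequence,
$f_x=o(w)$, $f_y\sim kx^{m-k}\prod_j(y-\alpha_j)^{\mu_j}$ and $|f_y|\approx w$.
\item[c)] If $0\le t=o(|x|)$, then
$\sup_{B(\pp,t)}|\nabla f|\approx|x|^{m-k}\prod_j(\rho_j+t)^{\mu_j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\gamma_s$ lies in the $j$-th canyon, then $|y-\gamma_s|\lesssim\rho_j$. Also
$\gamma_s'=o(1)$ and $\rho_j=o(|x|)$. Thus (\ref{eq:fy}) gives $|f_y|\lesssim w$
and $f_{xy}=o(\sum_jw/\rho_j)$. On the segment from $(x,\alpha_i)$ to $\pp$ we have
$\rho_j\le2\rho_j(\pp)$ for all $j$. Integrating along this segment,
\[
f_x(\pp)=f_x(x,\alpha_i)+o(w)=v_i'-\alpha_i'f_y(x,\alpha_i)+o(w)=v_i'+o(w).
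\]
By (\ref{eq:vprime}), $|v_i'|\approx w$ along an inner sequence and $v_i'=o(w)$
along an outer one. Together with (\ref{eq:fy}), this proves b). Passing to
subsequences, we obtain $|\nabla f|\approx w$.

On $B(\pp,t)$ we have $\rho_j\lesssim\rho_j(\pp)+t$. This ball contains a point
$(x,y')$ with $|y'-\alpha_j|\gtrsim t$ for all $j$, and there the reverse
inequalities hold. So c) follows from a).
\end{proof}

We now define the natural scale of $f$ on a full neighborhood of $0$ by
\[
\rho_f(\pp)=\min\Big\{|\pp|,\ \inf_{\qq}\big(|\pp-\qq|+|\qq|^{d(\qq)}\big)\Big\}.
\]
Here $\qq$ runs over small representatives of the curves $y=\alpha_j(x)$, at all
multiple lines, and $d(\qq)$ is the corresponding degree. The function $\rho_f$ is
$1$-Lipschitz. Its zero set $Z$ consists of $0$ and the critical points of $f$.
As $\pp\to\ell$ we have $\rho_f\approx\rho_i$, where $i$ is closest. Outside any
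conical neighborhood of the multiple lines, $\rho_f\approx|\pp|$ and
$|\nabla f|\approx|\pp|^{m-1}$. By Lemma~\ref{lem:grad}\,c) and Cauchy's
inequalities,
\begin{equation}\label{eq:hess}
|D^2f|\lesssim|\nabla f|/\rho_f\quad\text{off }Z.
\end{equation}
This bounds the derivative of $\log|\nabla f|$, and so
\begin{equation}\label{eq:slow}
\rho_f\approx\rho_f(\pp)\quad\text{and}\quad|\nabla f|\approx|\nabla f(\pp)|
\qquad\text{on }B(\pp,\rho_f(\pp)/2).
\end{equation}

\section{Portraits and bi-Lipschitz equivalence}\label{sec:portrait}

In this section and the next, $f=g\circ\Phi$ with $\Phi$ bi-Lipschitz. As in
\cite{S}, the Arzel\`a--Ascoli theorem gives a sequence of positive $s\to0$ along
which $\Phi(s\,\cdot)/s$ converges to a bi-Lipschitz homeomorphism $\Phi_0$ of
$\C^2$. In the limit we get $\tilde m=m$ and $H=\tilde H\circ\Phi_0$. So $\Phi_0$
maps the lines of $\{H=0\}$ onto those of $\{\tilde H=0\}$. It preserves their
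multiplicities, because $|H|\approx\operatorname{dist}(\cdot,\ell_i)^{k_i}$ near a
non-zero point of $\ell_i$. We order the lines of $g$ so that
$\Phi_0(\ell_i)=\tilde\ell_i$.

The aim of this section is the following result.

\begin{proposition}\label{prop:portrait}
Let $\ell$ be a rigid line of $f$. The frame of $g$ at $\tilde\ell$ can be rescaled
so that the two portraits agree and so that, writing $\Phi_0=(X_0,Y_0)$ in the two
frames,
\begin{equation}\label{eq:Phi0}
\Phi_0(x,0)=(x,0),\qquad \lim_{y\to0}Y_0(x,y)/y=1\quad(x\ne0).
\end{equation}
\end{proposition}

By symmetry, non-rigid lines then correspond to non-rigid lines, and there the
portraits agree in any frames. We begin with two lemmas. The first relation in
Lemma~\ref{lem:scale} goes back to \cite{HP2}. Lemma~\ref{lem:canyon} is
essentially contained in \cite{PT,MPT1,MPT2}; we prove it in the form we need,
which includes non-reduced germs.

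\begin{lemma}\label{lem:scale}
$|\nabla g|\circ\Phi\approx|\nabla f|$ and $\rho_g\circ\Phi\approx\rho_f$.
\end{lemma}

\begin{proof}
The first relation holds because $|\nabla f|$ is the pointwise Lipschitz constant
of $f$. Suppose that $\rho_f(\pp)/\rho_g(\Phi(\pp))\to0$ along a sequence. Then
$\rho_f(\pp)=o(|\pp|)$, so we may assume that $\pp$ tends to a multiple line. Let
$t$ be the geometric mean of $\rho_f(\pp)$ and $\rho_g(\Phi(\pp))$. By
Lemma~\ref{lem:grad}\,c), $\sup_{B(\pp,t)}|\nabla f|/|\nabla f(\pp)|\to\infty$. By
(\ref{eq:slow}), $|\nabla g|\approx|\nabla g(\Phi(\pp))|$ on $\Phi(B(\pp,t))$. This
contradicts the first relation. The opposite inequality follows by symmetry.
\end{proof}

Write $\Phi=(X,Y)$ in the frames at $\ell$ and $\tilde\ell$, and put
$(X_i,Y_i)=\Phi(x,\alpha_i(x))$.

\begin{lemma}\label{lem:canyon}
Let $\ell$ be rigid. After a rescaling at $\tilde\ell$, we have $X\sim x$ and
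$Y=o(x)$ as $(x,y/x)\to0$. The canyons of $g$ at $\tilde\ell$ correspond
bijectively to those of $f$ at $\ell$, in such a way that
\begin{equation}\label{eq:track}
\tilde d_i=d_i,\qquad Y_i=\tilde\alpha_i(X_i)+O(|x|^{d_i}).
\end{equation}
This correspondence preserves {\rm(P1)}, and the solutions of (\ref{eq:phi})
satisfy (\ref{eq:lip}) whenever $v_iv_j\neq0$.
\end{lemma}

\begin{proof}
Let $\pp=(x,\alpha_i(x))$, and suppose first that $d_i<\infty$. Then
$\rho_g(\Phi(\pp))\approx|x|^{d_i}$. So there is a point $\qq$ on a centre of $g$,
of some degree $\tilde d$, with
\[
|\Phi(\pp)-\qq|+|\qq|^{\tilde d}\lesssim|x|^{d_i}.
\]
The point $\Phi^{-1}(\qq)$ lies within $O(|x|^{d_i})$ of $\pp$. Hence
$|\qq|^{\tilde d}\ge\rho_g(\qq)\approx\rho_f(\Phi^{-1}(\qq))\approx|x|^{d_i}$, and
$\tilde d=d_i$ for small $x$. If $d_i=\infty$, then $\Phi(\pp)$ is a critical point
of $g$, so it lies on a centre of infinite degree.

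Let $\log x$ range over a left half-plane. By connectedness, $\Phi(\pp)$ stays close
to a single tangent line of $g$, which must be $\tilde\ell$. Choose $\log X_i$
continuously. For fixed $C$ and small $X$, the closed sets
$|Y-\tilde\alpha_j(X)|\le C|X|^{\tilde d_j}$ are disjoint. So there is one index
$j$, with $\tilde d_j=d_i$, such that
\begin{equation}\label{eq:track0}
Y_i=\tilde\alpha_j(X_i)+O(|x|^{d_i}).
\end{equation}
If $d_i<\infty$, then (\ref{eq:value}) gives $\tilde v_j(X_i)\sim v_i(x)$. Thus
$\tilde h_j=h_i$, and $\exp(h_i(\log X_i-\log x))$ has a non-zero limit. By
connectedness again, $\log X_i-\log x$ converges.

Since $\ell$ is rigid, we have found an $i$ such that $X_i/x$ tends to some
$c\ne0$. Rescale so that $c=1$. As $\Phi$ is Lipschitz,
$\Phi(x,y)=(x,0)+o(x)$ when $(x,y/x)\to0$. The same then holds for $\Phi^{-1}$. We
now repeat the previous paragraph with $\log X_i=\log x+o(1)$, and obtain a map
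$i\mapsto j$ satisfying (\ref{eq:track0}). The map obtained in this way from
$\Phi^{-1}$ is its inverse, because $\Phi^{-1}(X_i,\tilde\alpha_j(X_i))$ lies within
$O(|x|^{d_i})$ of $\pp$, and symmetrically. We renumber so that $j=i$. Then
(\ref{eq:track}) holds and $\tilde v_i\sim v_i$.

If $d_i<\infty$, take $t=|x|^{d_i-\eta}$ with $\eta>0$ small.
Lemma~\ref{lem:grad}\,c) gives
$\sup_{B(\pp,t)}|\nabla f|\approx|x|^{h_i-1-\eta\mu_i}$, and likewise for $g$ at
$\Phi(\pp)$. Hence $\tilde\mu_i=\mu_i$. If $d_i=\infty$, take $t=|x|^\eta$ with
$\eta$ large. The exponent of $|x|$ in the supremum is then an affine function of
$\eta$ with slope $\mu_i$, and again $\tilde\mu_i=\mu_i$.

Finally, if $v_i\ne0$, then (\ref{eq:value}) gives
$\tilde v_i(X_i)-\tilde v_i(\varphi_i)=O(|x|^{h_i+d_i-1})$. Hence
$X_i=\varphi_i+O(|x|^{d_i})$. Since $X_i-X_j=O(\alpha_i-\alpha_j)$, we obtain
(\ref{eq:lip}).
\end{proof}

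It remains to treat (P2). We use the following result of C\^amara and Fernandes
\cite[Prop.~3.1]{CF}: \emph{if $P,Q$ are non-constant entire functions,
$\psi\colon\C\to\C$ is Lipschitz and $P=Q\circ\psi$, then $\psi$ is a complex affine
automorphism of $\C$.}

\begin{proof}[Proof of Proposition~\ref{prop:portrait}]
We normalize as in Lemma~\ref{lem:canyon}. Since $\tilde\alpha_j'=o(1)$, relation
(\ref{eq:track}) gives, for $i\ne j$,
\[
Y_i-Y_j=(\tilde\alpha_i-\tilde\alpha_j)(X_i)+o(\alpha_i-\alpha_j).
\]
So $\tilde\delta_{ij}\ge\delta_{ij}$, with equality by symmetry. Hence we have limits
\begin{equation}\label{eq:lambda}
\lambda_{ij}=\lim_{x\to0}\frac{\tilde\alpha_i-\tilde\alpha_j}{\alpha_i-\alpha_j}
=\lim_{x\to0}\frac{Y_i-Y_j}{\alpha_i-\alpha_j}\in\C^*.
\end{equation}
Both $\Phi$ and $\Phi^{-1}$ preserve inner sequences, so they preserve outer ones.
We shall study $J=f_y/(g_Y\circ\Phi)$ along outer sequences.

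Take an outer sequence $\pp=(x,y)$ and an index $i$ such that $t=y-\alpha_i(x)$
satisfies $|t|\lesssim|y-\alpha_j|$ for all $j$. For instance, $i$ may be closest
along a subsequence. Passing to a subsequence, assume that the limits
$z_j=\lim(\alpha_j-\alpha_i)/t$ exist in $\C\cup\{\infty\}$. None of them equals $1$.
Let $S=\{j:z_j\ne\infty\}$, which contains $i$, and let $\mu_S=\sum_{j\in S}\mu_j$.
Note that $|x|^{d_j}=o(t)$ for $j\in S$.

\smallskip
\noindent\textbf{Claim 1.} Along a further subsequence, $J(\pp)$ and
$(Y(\pp)-Y_i)/t$ tend to the same number $\beta$, and
\begin{equation}\label{eq:beta}
\beta^{1+\mu_S}\prod_{j\notin S}\lambda_{ij}^{\mu_j}=1,\qquad
\lambda_{ij}=\beta\ \text{ if }z_j\ne0,\infty.
\end{equation}

Consider the functions of $z\in\C$
\[
\frac{f(x,\alpha_i+tz)-v_i(x)}{tf_y(\pp)},\qquad
\frac{g(X_i,Y_i+tz)-v_i(x)}{tf_y(\pp)},\qquad
\frac{Y(x,\alpha_i+tz)-Y_i}{t}.
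\]
All three vanish at $z=0$. By (\ref{eq:fy}), (\ref{eq:track}) and
(\ref{eq:lambda}), the first two converge locally uniformly to polynomials $P$ and
$Q$ with
\[
P'(z)=\prod_{j\in S}\Big(\frac{z-z_j}{1-z_j}\Big)^{\mu_j},\qquad
Q'(z)=\prod_{j\in S}\Big(\frac{z-\lambda_{ij}z_j}{1-z_j}\Big)^{\mu_j}
\prod_{j\notin S}\lambda_{ij}^{\mu_j},
\]
where $\lambda_{ii}z_i$ stands for $0$. Along a subsequence, the third converges
locally uniformly to a Lipschitz function $\psi$.

We check that $g_X=o(w(\pp))$ at points within $O(t)$ of $(X_i,Y_i)$. At such points
$\tilde\rho_l\lesssim\rho_l(\pp)$ for all $l$, and the closest index $j$ lies in $S$.
So $g_X=\tilde v_j'+o(w(\pp))$ by Lemma~\ref{lem:grad}\,a). Moreover,
$\rho_l(x,\alpha_j)\lesssim\rho_l(\pp)$ for all $l$, and
$\rho_j(x,\alpha_j)=o(\rho_j(\pp))$. Thus $|\tilde v_j'|\approx|v_j'|=o(w(\pp))$ by
(\ref{eq:vprime}), as required.

Now $X(x,\alpha_i+tz)-X_i=O(t)$. So replacing $X$ by $X_i$ in the identity
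$f=g(X,Y)$ causes an error $o(tf_y(\pp))$. In the limit, $P=Q\circ\psi$. By the
result of \cite{CF} quoted above, $\psi(z)=\beta z$ with $\beta\ne0$.

Comparing leading coefficients in $P'(z)=\beta Q'(\beta z)$ gives the first part of
(\ref{eq:beta}). The second part holds because $\psi(z_j)=\lambda_{ij}z_j$ by
(\ref{eq:lambda}). Also $(Y(\pp)-Y_i)/t\to\psi(1)=\beta$. Finally, passing from $X_i$
to $X(\pp)$ moves the polar arcs of $g$ by $o(t)$. So (\ref{eq:fy}) gives
$1/J(\pp)\to Q'(\beta)=P'(1)/\beta=1/\beta$. This proves Claim 1.

\smallskip
\noindent\textbf{Claim 2.} There is $b\in\C^*$ such that $J\to b$ along every outer
sequence.

By (\ref{eq:beta}), all the numbers $\beta$ lie in one finite set. Consider
\[
\Omega=\{0<|x|<\eta,\ |y|<\varepsilon|x|,\ |y-\alpha_j|>|x|^{d_j}/\varepsilon
\text{ for all }j\},
\]
with $\eta$ small in terms of $\varepsilon$. This set is connected: it fibres over a
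punctured disc, and each fibre is a disc minus finitely many disjoint closed discs or
points. A sequence is outer iff it eventually lies in each such $\Omega$. By Claim 1,
$J$ maps a small enough $\Omega$ into any prescribed neighborhood of the finite set.
Claim 2 follows from connectedness.

\smallskip
Given $i\ne j$, apply Claim 1 to $y=\alpha_i+\theta(\alpha_j-\alpha_i)$ with
$\theta\in\C$ generic. This gives an admissible outer sequence with $z_j=1/\theta$.
Hence $\lambda_{ij}=b$ for all $i\ne j$, and (\ref{eq:beta}) becomes $b^k=1$. So we may
replace $\tilde n$ by $b\tilde n$. This makes $b=1$ and leaves $X$ and the values
unchanged. Now (P2) agrees, and so do (P1) and (P3) by Lemma~\ref{lem:canyon}.

The first part of (\ref{eq:Phi0}) follows from Lemma~\ref{lem:canyon}. For the second,
take $\kappa>1$ smaller than all $d_j$, $\ord\alpha_j$ and $\ord\tilde\alpha_j$. A
sequence $\pp\to\ell$ with $|y|\ge|x|^\kappa$ is outer, with $t\sim y$ and $Y_i=o(y)$.
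By the two claims, $Y/y\to1$ along every such sequence. For fixed $x,y\ne0$ we have
$|sy|\ge|sx|^\kappa$ when $s$ is small, so this estimate passes to $\Phi_0$.
\end{proof}

\section{Phases and bi-Lipschitz equivalence}

The next result completes the proof that (1) implies (3) in Theorem~\ref{thm:main}.
In this section the indices refer to tangent lines.

\begin{proposition}\label{prop:phase}
Rescale the frames of $g$ at the rigid lines as in Proposition~\ref{prop:portrait}.
Then the frames at the remaining lines can be rescaled so that $f$ and $g$ have the
same phase.
\end{proposition}

\begin{proof}
On $\C^2\setminus\ell_j$ put $\vartheta_j=(\tilde L_j\circ\Phi_0)/L_j$. Then
$|\vartheta_j|\approx1$ and $\tilde A\prod_j\vartheta_j^{k_j}=A$. Near a point of
$\ell_j\setminus\{0\}$, this identity expresses $\vartheta_j^{k_j}$ through the other
$\vartheta_l$. The complement of $\ell_j$ in a small ball is connected, so $\vartheta_j$
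agrees there with one branch of the $k_j$-th root. Thus $\vartheta_j$ extends to a
locally Lipschitz map $\C^2\setminus\{0\}\to\C^*$.

Since $\C^2\setminus\{0\}$ is simply connected, $\vartheta_j$ has a continuous logarithm
$\sigma_j$, and $\sum_jk_j\sigma_j$ is constant. The local Lipschitz constant of
$\sigma_j$ at $\pp$ is $O(1/|\pp|)$. This is clear outside a cone around $\ell_j$, and
inside the cone it follows from the constancy of the sum.

Let $\ell_i$ be rigid. By (\ref{eq:Phi0}), $\vartheta_j=\tilde\Delta_{ji}/\Delta_{ji}$ on
$\ell_i\setminus\{0\}$ for every $j$, including $j=i$. So $\sigma_j$ takes a constant
value $\sigma_{ji}$ there. If $\ell_i$ and $\ell_j$ are both rigid, then
$c_{ij}=\sigma_{ij}-\sigma_{ji}$ lies in $2\pi\ii\Z$.

\smallskip
\noindent\textbf{Claim.} For any three distinct rigid lines, say
$\ell_1,\ell_2,\ell_3$, we have $c_{12}+c_{23}+c_{31}=0$.

Take an affine line parallel to $\ell_3$ and distinct from it. Give it the affine
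coordinate $z$ for which it meets $\ell_1$ at $0$ and $\ell_2$ at $1$. Let $\xi$ and
$\eta$ be the restrictions to it of $\sigma_1-\sigma_3$ and $\sigma_2-\sigma_3$. These
are Lipschitz functions with derivatives $O(1/|z|)$ at infinity. As $z\to\infty$, they
tend to $\sigma_{13}-\sigma_{33}$ and $\sigma_{23}-\sigma_{33}$.

The functions $ze^\xi$ and $(z-1)e^\eta$ are constant multiples of
$(\tilde L_1/\tilde L_3)\circ\Phi_0$ and $(\tilde L_2/\tilde L_3)\circ\Phi_0$. So they
satisfy an affine relation, and almost everywhere
\[
0=\Big(\frac{dz}z+d\xi\Big)\wedge\Big(\frac{dz}{z-1}+d\eta\Big)
=d\Big(\xi\,\frac{dz}{z-1}-\eta\,\frac{dz}z+\xi\,d\eta\Big).
\]
Apply Stokes' formula, which is valid for Lipschitz $\xi$ and $\eta$, to a large disc
minus small discs around $0$ and $1$. On each boundary circle the oscillation of $\xi$
tends to $0$ and the total variation of $\eta$ is bounded, so $\oint\xi\,d\eta\to0$. In
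the limit,
\[
\xi(\infty)-\eta(\infty)=\xi(1)-\eta(0).
\]
This says that
$\sigma_{13}-\sigma_{23}=(\sigma_{12}-\sigma_{32})-(\sigma_{21}-\sigma_{31})$, which is
the Claim.

\smallskip
If there is a rigid line, fix one, $\ell_{i_0}$, and subtract $c_{ii_0}$ from $\sigma_i$
for each rigid $\ell_i$. By the Claim, all the $c_{ij}$ now vanish. We may therefore
choose the logarithms for $g$ so that
\[
\log\tilde A=\log A-\sum_jk_j\sigma_j,\qquad
\tilde\omega_{ji}=\omega_{ji}+\sigma_{ji}\quad(\ell_i\text{ rigid},\ 1\le j\le r).
\]
Then $\tilde N_i=N_i$ for every rigid $\ell_i$. The other coordinates are adjusted as in
Remark~\ref{rem:finite}.
\end{proof}

Conversely, the phase is the only obstruction to matching two framed initial forms.

\begin{lemma}\label{lem:cone}
Let $H$ and $\tilde H$ have framings with the same multiplicities and the same phase.
Then there is a semialgebraic $C^2$ diffeomorphism $\Psi_0$ of $\C^2\setminus\{0\}$ which
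commutes with multiplication by scalars, satisfies $\tilde H\circ\Psi_0=H$, and has the
form
\begin{equation}\label{eq:Psi0}
\Psi_0(x,y)=(x,x\psi_i(y/x)),\qquad\psi_i(z)=z+O(z^2)\text{ analytic},
\end{equation}
in the $i$-th frames, on a conical neighborhood of each $\ell_i$.
\end{lemma}

\begin{proof}
We first join the two framed forms by a path of framed forms. Choose logarithms with
$\tilde N_i=N_i$ for all $i$. The tuples $(A,e_1,\dots,e_r)$, with $A\ne0$ and the $e_i$
spanning distinct lines, form a connected set. The hypersurfaces $A=0$ and
$\det(e_i,e_j)=0$, $i<j$, are irreducible and distinct. A small loop around a generic
point of one of them changes the corresponding logarithm by $2\pi\ii$ and fixes the
others. So some path from $(A,e)$ to $(\tilde A,\tilde e)$ continues $\log A$ and the
$\omega_{ij}$, $i\neq j$, into $\log\tilde A$ and the $\tilde\omega_{ij}$.

Along this path define $\omega_{ii}$ by (\ref{eq:N}), keeping $N_i$ constant. It ends at
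$\tilde\omega_{ii}$. The solutions $n$ of $\det(e_i,n)=\exp\omega_{ii}$ form an affine
line, so we can join $n_i$ to $\tilde n_i$ through such solutions. This gives the path.

The existence of $\Psi_0$ defines an equivalence relation on framed forms. It is
therefore enough to treat the case where the second framed form is close to the first.
Write $H(xe_i+yn_i)=x^ms_i(y/x)^{k_i}$ with $s_i(z)=z+O(z^2)$. Let $T_i$ be the map
(\ref{eq:Psi0}) with $\psi_i=\tilde s_i^{-1}\circ s_i$. It is semialgebraic, it satisfies
$\tilde H\circ T_i=H$, and it is $C^1$-close to the identity on a fixed cone around
$\ell_i$. Take semialgebraic $C^2$ cut-off functions $\chi_i$ on $\mathbb P^1$, with
small disjoint supports and equal to $1$ near $\ell_i$. Put
\[
T=\id+\sum_i\chi_i\,(T_i-\id),\qquad \Psi_0=\Big(\frac{H}{\tilde H\circ T}\Big)^{1/m}T.
\]
The quotient is a function on $\mathbb P^1$ which equals $1$ near the $\ell_i$ and is
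$C^1$-close to $1$ everywhere; we take its principal root. Then $D\Psi_0$ is uniformly
close to the identity, so $\Psi_0$ is a diffeomorphism. The other properties hold by
construction.
\end{proof}

\section{Construction of bi-Lipschitz equivalences}

We now assume condition (3) of Theorem~\ref{thm:main} and prove (2). The symbols $D$,
$\partial_x$ and $\partial_y$ denote real differentials. Put $W=|\nabla f|$ and
$\rho=\rho_f$. All the constructions below stay within globally subanalytic maps. If $f$
and $g$ are polynomials, then the series $\alpha_i$, $\tilde\alpha_i$ and $\varphi_i$ are
algebraic, and the constructions are semialgebraic.

\begin{proposition}\label{prop:approx}
There is a subanalytic bi-Lipschitz homeomorphism germ $\Psi$, of class $C^2$ off the
origin, with the following property. The functions $f_t=(1-t)f+t\,g\circ\Psi$ satisfy
\begin{equation}\label{eq:approx}
|f_1-f_0|\lesssim\rho W,\qquad|Df_t|\lesssim W,\qquad|D^2f_t|\lesssim W/\rho
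\end{equation}
off $Z$, and the smallest singular value of $Df_t\colon\mathbb R^4\to\mathbb R^2$ is
$\gtrsim W$. These estimates are uniform in $t\in[0,1]$.
\end{proposition}

\begin{proof}
Take $\Psi_0$ from Lemma~\ref{lem:cone}. At a multiple line $\ell$, work in the two frames
and take the $\varphi_j$ from Lemma~\ref{lem:phi}. We want to send $(x,\alpha_j)$ to
$(\varphi_j,\tilde\alpha_j\circ\varphi_j)$, which requires the corrections
\[
E_j(x)=(\varphi_j,\tilde\alpha_j\circ\varphi_j)-\Psi_0(x,\alpha_j).
\]
These are pairs of Puiseux series of order $>1$. By (P2) and (\ref{eq:lip}), we have
$\tilde\alpha_j\circ\varphi_j-\tilde\alpha_i\circ\varphi_i\sim\alpha_j-\alpha_i$. Together
with (\ref{eq:Psi0}), this gives
\begin{equation}\label{eq:E}
E_j-E_i=\big(O(\alpha_j-\alpha_i),\ o(\alpha_j-\alpha_i)\big).
\end{equation}
We interpolate with Shepard's weights \cite{Sh}:
\[
E(x,y)=\sum_j\chi_jE_j(x),\qquad
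\chi_j=\frac{|y-\alpha_j|^{-2}}{\sum_l|y-\alpha_l|^{-2}}.
\]
The weights extend real analytically across the centres, and $E(x,\alpha_j)=E_j$. By
Lemma~\ref{lem:phi}, $E$ does not depend on the choice of $\log x$.

\smallskip
\noindent\textbf{Claim 1.} Let $x\to0$ with $|y|\le|x|$, and let $i$ be closest. Then
\[
E=o(x),\quad\partial_xE=o(1),\quad\partial_yE=(O(1),o(1)),\quad|D^2E|\lesssim1/\rho_i.
\]
If moreover $|y|\approx|x|$, then $\partial_yE=o(1)$.

For $j\ne i$ put $q_j=(y-\alpha_i)/(y-\alpha_j)$. Then
\[
E=E_i+\sum_{j\ne i}\chi_j(E_j-E_i),\qquad\chi_j=\frac{|q_j|^2}{1+\sum_{l\ne i}|q_l|^2}.
\]
The centres satisfy $\alpha_l'=o(1)$ and $\alpha_l''=o(1/x)$. So (\ref{eq:closest}) gives
\[
q_j=O(\rho_i/\rho_j),\quad\partial_yq_j=O(1/\rho_j),\quad\partial_xq_j=o(1/\rho_j),\quad
D^2q_j=O(1/\rho_j^2).
\]
Hence $D^s\chi_j=O(\rho_i^{2-s}/\rho_j^2)$ for $s=0,1,2$, and
$\partial_x\chi_j=o(\rho_i/\rho_j^2)$. By (\ref{eq:E}),
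$E_j-E_i=(O(\rho_j),o(\rho_j))$. Since this is a pair of Puiseux series, its $s$-th
derivative is $O(\rho_j/|x|^s)$. Also, the $s$-th derivative of each $E_l$ is
$o(|x|^{1-s})$. Leibniz's rule now gives the four estimates. If $|y|\approx|x|$, then
$E_j-E_i=o(\rho_j)$, which gives the last assertion. This proves Claim 1.

\smallskip
At each multiple line, multiply $E$ by a semialgebraic $C^2$ cut-off function of $y/x$,
equal to $1$ near $0$ and with small support. Let $\Psi$ be the sum of $\Psi_0$ and these
terms, with $\Psi(0)=0$. Then $\Psi=\Psi_0+o(|\pp|)$ and $|D^2\Psi|\lesssim1/\rho$. If
$\pp\to0$ outside a conical neighborhood of the multiple lines, then
$D\Psi=D\Psi_0+o(1)$. If $(x,y/x)\to0$ at a multiple line, then, writing $\Psi=(X,Y)$,
\begin{equation}\label{eq:DPsi}
\begin{pmatrix}\partial_xX&\partial_yX\\ \partial_xY&\partial_yY\end{pmatrix}
=\begin{pmatrix}\id+o(1)&O(1)\\ o(1)&\id+o(1)\end{pmatrix}.
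\end{equation}
So $D\Psi$ and its inverse are bounded on a punctured ball, and the Jacobian has constant
sign there. The local degree of $\Psi$ at $0$ equals that of $\Psi_0$, which is $\pm1$.
Thus each small value has exactly one preimage, and $\Psi$ is a bi-Lipschitz homeomorphism
germ.

\smallskip
\noindent\textbf{Claim 2.} The estimates (\ref{eq:approx}) hold.

Let $\pp\to\ell$. Integrate (\ref{eq:DPsi}) along the segment from $(x,\alpha_j)$ to $\pp$.
This gives $X-\varphi_j=O(y-\alpha_j)$ and $Y-\tilde\alpha_j(\varphi_j)\sim y-\alpha_j$. As
$\tilde\alpha_j'=o(1)$, we obtain
\begin{equation}\label{eq:ratio}
X\sim x,\qquad Y-\tilde\alpha_j(X)\sim y-\alpha_j(x)\quad\text{for all }j.
\end{equation}
Hence $\tilde\rho_j\circ\Psi\sim\rho_j$. It follows that $\rho_g\circ\Psi\approx\rho$ and
$|\nabla g|\circ\Psi\approx W$. These two relations are clear away from the multiple lines.
The chain rule and (\ref{eq:hess}) now bound $Df_t$ and $D^2f_t$.

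By (\ref{eq:phi}), $f_1=f_0$ at $(x,\alpha_i)$. If $i$ is closest to $\pp$, then
$W\lesssim W(\pp)$ on the segment from that point to $\pp$. So $|f_1-f_0|\lesssim\rho W$.
Away from the multiple lines, both $f_0$ and $f_1$ are $O(|\pp|^m)=O(\rho W)$. This proves
Claim 2.

\smallskip
It remains to bound the smallest singular value from below. Arguing by contradiction and
passing to a subsequence, we only have to consider three kinds of sequences $\pp\to0$. In
each case the estimate is uniform in $t$.
\begin{itemize}
\item Suppose that $\pp$ stays outside a conical neighborhood of the multiple lines. Since
$\tilde H\circ\Psi_0=H$, we have $Df_t=DH+o(|\pp|^{m-1})$. The map $DH$ is complex linear,
of norm $\approx W$.
\item Suppose that $\pp\to\ell$ is outer. By (\ref{eq:ratio}), so is $\Psi(\pp)$.
Lemma~\ref{lem:grad}\,b) gives $g_X\circ\Psi=o(W)$ and $g_Y\circ\Psi\sim f_y$. By
(\ref{eq:DPsi}), $\partial_yf_t=f_y+o(W)$, and $|f_y|\approx W$.
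\item Suppose that $\pp\to\ell$ is inner, with index $i$. Then so is $\Psi(\pp)$.
Lemma~\ref{lem:grad}\,a) and (P1) give $g_X\circ\Psi=\tilde v_i'(X)+o(W)=f_x+o(W)$. By
(\ref{eq:DPsi}), $\partial_xf_t=f_x+o(W)$, and $|f_x|\approx W$.
\end{itemize}
In each case the smallest singular value is $\gtrsim W$.
\end{proof}

One could finish by integrating a vector field of the kind used by Kuo \cite{K}. We take
finitely many implicit steps instead, so that the resulting map is subanalytic.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (2) implies (1). By Propositions~\ref{prop:portrait} and~\ref{prop:phase}, (1)
implies (3). Assume (3), and take $\Psi$ and $f_t$ from Proposition~\ref{prop:approx}. Off
$Z$, the right inverse $R_t=Df_t^{\top}(Df_tDf_t^{\top})^{-1}$ of $Df_t$ is $C^1$, with
\[
|R_t|\lesssim1/W,\qquad|DR_t|\lesssim1/(\rho W).
\]
Let $|s-t|\le\eta$. For $\pp\notin Z$, consider the following equation in $\tau\in\C$:
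\begin{equation}\label{eq:step}
f_s(\pp+R_s(\pp)\tau)=f_t(\pp).
\end{equation}
Fix a small constant $c>0$. By (\ref{eq:slow}) and (\ref{eq:approx}), on the disc
$|\tau|\le c\rho W$ the $\tau$-derivative of the left side is within $1/2$ of the identity.
Also $|f_t-f_s|\lesssim\eta\rho W$. So, for small $\eta$, equation (\ref{eq:step}) has a
unique solution $\tau(\pp)$ in this disc, and $|\tau|\lesssim\eta\rho W$. The function $\tau$
is $C^1$ by the implicit function theorem. It is subanalytic, being the solution of least
modulus.

Put $\Theta(\pp)=\pp+R_s(\pp)\tau(\pp)$. Differentiating (\ref{eq:step}), we get
\[
Df_s(\Theta)\,R_s\,D\tau=Df_t-Df_s(\Theta)-Df_s(\Theta)\,(DR_s)\tau=O(\eta W).
\]
Thus $D\tau=O(\eta W)$. Therefore $\Theta-\id=O(\eta\rho)$ and $D(\Theta-\id)=O(\eta)$.
Extend $\Theta$ continuously by the identity on $Z$. Since $Z$ has real codimension at least
$2$, the map $\Theta-\id$ is $O(\eta)$-Lipschitz on a ball. So for a fixed small $\eta$, the
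map $\Theta$ is a subanalytic bi-Lipschitz homeomorphism germ with $f_s\circ\Theta=f_t$.
Composing finitely many such maps with $\Psi$ gives (2).
\end{proof}

\section{Comparison with analytic equivalence}

By (\ref{eq:value}), replacing a centre $\alpha_i$ by a polar arc in the same canyon changes
$u_i$ by $O(x^{d_i})$. So portraits may be computed on polar arcs, as we do in this section.
The values $v_i$ are then critical values of $y\mapsto f(x,y)$.

\begin{proof}[Proof of Corollary~\ref{cor:qh}]
Give $x$ and $y$ the weights $1$ and $\delta=q/p$. Put $h=\nu/p$, $k=\deg P$ and
$m=\ord_0F$, so that $h=m-k+k\delta$. After scaling $y$, we may assume that $P$ is monic. A
monomial of weight $>h$ and degree $\le m$ is divisible by $y^{k+1}$. If $F$ has an isolated
singularity, then $m\le k+1$, and therefore $\ord_0f=m$. Whenever $\ord_0f=m$, the same
observation shows that the standard basis is a frame at $\{y=0\}$, with multiplicity $k$.

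Since $x^{-h}f(x,zx^\delta)\to P(z)$, the polar arcs are $\gamma_s=z_sx^\delta+o(x^\delta)$,
where the $z_s$ are the roots of $P'$. Also $f(x,\gamma_s)=P(z_s)x^h+o(x^h)$. At $d=\delta$
the left side of (\ref{eq:d}) equals $h-\delta<h-1$. So all the canyons have degree
$>\delta$.

a) Write $g$ in a frame with the same $m$, $k$ and portrait, and number its polar arcs
according to the correspondence of canyons. By (P2),
$\tilde\gamma_s-\tilde\gamma_{s'}=\gamma_s-\gamma_{s'}+o(x^\delta)$. The mean $\theta(x)$ of the
$\tilde\gamma_s-\gamma_s$ is invariant under conjugation, so it is analytic, of order at least
$2$. Replace $g$ by $g(x,y+\theta(x))$. This keeps the portrait, and now
$\tilde\gamma_s=z_sx^\delta+o(x^\delta)$. By (\ref{eq:fy}),
$x^{\delta-h}g_y(x,zx^\delta)\to P'(z)$. By (P1), $x^{-h}g(x,\tilde\gamma_s)\to P(z_s)$. Hence
$x^{-h}g(x,zx^\delta)\to P(z)$, which means that $g$ has principal part $F$.

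b) Here the $z_i$ are distinct and $P(z_i)\ne0$. So each canyon contains one polar arc,
$h_i=h$ and $\delta_{ij}=\delta$. Suppose that $g\neq f$ has principal part $F$. Let $R$ be the
part of $g-f$ of lowest weight, and let $e>h$ be that weight. Since the critical points of $P$
are non-degenerate,
\begin{equation}\label{eq:R}
\tilde v_i-v_i=R(1,z_i)x^e+o(x^e).
\end{equation}
The weighted degree $\nu+q-p$ corresponds to the weight $h+\delta-1$. If $e\ge h+\delta-1$, then
$\varphi_i=x+O(x^\delta)$, and the portraits agree. There is at most one other tangent line, and
it is simple, so $\Gamma=0$. By Theorem~\ref{thm:main}, $g$ is bi-Lipschitz equivalent to $f$.

Conversely, let $g$ be bi-Lipschitz equivalent to $f$, and normalize it as in a). The mean
$\varphi$ of the $\varphi_i$ is analytic, and $\varphi_i=\varphi+O(x^\delta)$ by (\ref{eq:lip}).
After replacing $g$ by $g(\varphi(x),y)$, we have $\tilde v_i=v_i+O(x^{h+\delta-1})$.

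Suppose that $e<h+\delta-1$. By (\ref{eq:R}), $R(1,z_i)=0$ for all $i$. Division with respect to
$y$ shows that $F_y/x^{m-k}$ divides $R$. If $m-k=1$, then $k\delta<e<(k+1)\delta$, so $R$
contains no pure power of $y$, and $x$ divides $R$ too. In both cases $R=SF_y$, where $S$ is a
polynomial of weight $e-h+\delta>\delta$. Replacing $g$ by $g(x,y-S)$ keeps the critical values
$\tilde v_i$ and increases $e$. After finitely many steps, $e\ge h+\delta-1$ or $g=f$.
\end{proof}

\begin{remark}\label{rem:CF}
Let $f=F$ and $g=G$ be non-homogeneous quasihomogeneous polynomials with the same weights, and
suppose that they are bi-Lipschitz equivalent. The only rigid line of either is $\{y=0\}$. So the
frame of $G$ in a) can be taken diagonal. Moreover, $\theta$ is a constant multiple of $x^\delta$,
and it vanishes unless $p=1$. These changes of coordinates preserve the weights, so they turn $G$
into $F$ itself. This is the main theorem of \cite{CF}.
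\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:three}]
Let $f$ and $g$ be bi-Lipschitz equivalent, of order at most $3$. Suppose first that the tangent
cone is not a triple line. The classical analytic normal forms are then $y$, $y^2$, $y^2+x^n$,
$xy^2$ and $x(y^2+x^n)$, with $n\ge2$ (cf.\ \cite{AGV}). They are distinguished by the $k_i$ and by
(P1).

Otherwise, the versal unfolding of $y^3$ lets us write both germs in the form $y^3+a(x)y+b(x)$, with
$\ord a\ge3$ and $\ord b\ge4$. Rescalings preserve this form, so we may assume that the portraits
agree. The polar arcs of $f$ are $\pm\gamma$, where $a=-3\gamma^2$, and the values are
$v_\pm=b\mp2\gamma^3$. Put $\delta=\ord\gamma$. If one of the values vanishes, then both germs are
analytically equivalent to $y^2(y+x^\delta)$, or both to $y^3$.

Suppose that there is one canyon, with a value of finite order $h>3$. By (\ref{eq:h}),
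$\ord a=2\delta\ge h-1$. Hence $\ord b=h$, and we may assume $b=x^h$. In the weights of $y^3+x^h$,
the terms of $a(x)y$ lie above both $x^h$ and $x^{h-2}y$. Every monomial above $x^{h-2}y$ belongs to
the Jacobian ideal of $y^3+x^h$. So the usual reduction \cite[\S12]{AGV} takes $f$, and likewise $g$,
to $y^3+x^h$.

Finally, suppose that there are two canyons, with non-zero values. By (\ref{eq:h}),
$h_\pm-1>2\delta$. Put $v_{\pm,t}=\tilde v_\pm\circ(x+t(\varphi_\pm-x))$. By (\ref{eq:lip}), the leading
term of $v_{+,t}-v_{-,t}$ has order $3\delta$ and does not depend on $t$. Conjugation permutes the two
signs. Hence $v_{\pm,t}=b_t\mp2\gamma_t^3$ for an analytic family $G_t=y^3-3\gamma_t^2y+b_t$, which joins
$g$ to $f$. We have $\partial_tv_{\pm,t}=\xi_\pm\partial_xv_{\pm,t}$, where
\[
\xi_\pm=\frac{\varphi_\pm-x}{1+t(\varphi_\pm'-1)},\qquad\xi_+-\xi_-=O(x^\delta).
\]
Thus $\xi_\pm=B_0\pm B_1\gamma_t$, with $B_0,B_1$ analytic in $(x,t)$ and $B_0(0,t)=0$. The function
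$\partial_tG_t-(B_0+B_1y)\partial_xG_t$ vanishes on $y=\pm\gamma_t$, so it equals $S\,\partial_yG_t$ with
$S$ analytic. It has order at least $4$ in $(x,y)$, so $S(0,0,t)=0$. The flow of
$\partial_t-(B_0+B_1y)\partial_x-S\partial_y$ is then an analytic trivialization of the family.
\end{proof}

\noindent\textbf{A final remark on the phase.} We conclude by verifying the assertion made about
(\ref{eq:example}). Let $\lambda^3=1$, and give $f_\lambda$ the framing
\[
e_1=(1,0),\quad n_1=(0,1),\qquad e_2=(0,1),\quad n_2=(\lambda,0).
\]
In either frame the germ has the form $x^3y^3+x^5y^2+x^{10}+c'x^2y^5+c''y^{10}$. The centres are $0$ and
$-\frac23x^2$, of degrees $4$ and $3$. The values have leading terms $x^{10}$ and $\frac4{27}x^9$, and
(P3) is trivial. So the portrait is the same at both lines and for all three values of $\lambda$. A
rescaling that preserves it has $c^{10}=c^9=1$ and $b=c^2$, and is therefore trivial.

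Here $\Gamma\cong\Z/3$ by means of $N_1-N_2$, and (\ref{eq:N}) gives
\[
\exp\big(2\pi\ii(N_1-N_2)/3\big)=-\Delta_{11}/\Delta_{22}=\lambda^{-1}.
\]
Exchanging the two lines inverts this number. By Theorem~\ref{thm:main}, $f_\lambda$ is bi-Lipschitz
equivalent to $f_1$ only for $\lambda=1$. Thus no collection of invariants read from the portraits alone
can be complete. This applies in particular to the Henry--Parusi\'nski invariant and its refinement (P3).

\end{document}
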